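\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title{Asymptotically optimal feedback codes for list decoding over binary channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Block coding over a binary-input channel with noiseless feedback is studied when the receiver may output a list of $L$ messages. The noise is either adversarial or memoryless and symmetric. In the latter case the error probability is a risk-sensitive cost. The main result is that an encoder built from a barrier strategy for an underlying game is asymptotically optimal in both settings. It follows that the list decoding radius with feedback equals $\frac12-\frac1{2^{L+2}-2}$ for every $L$, which settles a problem that Gupta and Zhang left open for $L\ge3$. The result also gives, for every $L$, the largest rate at each fraction of adversarial errors, and the reliability function at each rate below capacity.
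\end{abstract}

\section{Introduction}

This paper belongs to the study, begun by Berlekamp \cite{Ber}, of coding with noiseless feedback as a game between a transmitter and the noise. The transmitter holds one of $M$ messages and sends $n$ bits, learning each channel output before choosing the next bit. The receiver names $L$ messages, and succeeds if the true one is among them. We consider both an adversary that flips up to $\tau n$ bits and a memoryless symmetric channel, and solve the two problems asymptotically for every $L$. The method has a parallel in the work of Atar and Cohen \cite{AC} on risk-sensitive control of queues. There, an exponential cost is analyzed through a game whose state reduces to a scalar workload, and the minimizer keeps the workload below a barrier by rejecting work at a fixed price.

For adversarial noise and $L=1$ the answer is classical. The largest correctable fraction of errors, called the \emph{radius}, is $1/3$, and the optimal rate follows the Hamming bound and then a tangent to it \cite{Ber,Zig76}; see also \cite{SW}. The list version was considered by Shayevitz \cite{Sha}. The closest work to ours is that of Gupta and Zhang \cite{GZ}. They proved that the radius is at most
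\begin{equation}\label{r}
r=\frac12-\frac1{2k},\qquad\text{where } k=2^{L+1}-1,
\end{equation}
and that the value $r=3/7$ is attained for $L=2$. They also showed that their technique for $L=2$ does not reach \eqref{r} in general. To our knowledge the radius has remained unknown for every $L\ge3$. Codes without feedback attain only $\frac12-\Theta(L^{-1/2})$ \cite{Bli}. We show that \eqref{r} is attained for all $L$, and find the whole trade-off between rate and errors.

For memoryless symmetric noise, the sphere-packing bound continues to hold with feedback \cite{Dob}. Random codes with list size $L$ attain it where its slope is at most $L$ in absolute value \cite[Problem 5.20]{Gal}. For $L=1$, the zero-rate exponent of the binary symmetric channel with feedback is found in \cite{Ber,Bur22}, and encoders based on tilted posterior probabilities are analyzed in \cite{Zig70,Dya,Bur88,NZ}. We know of no earlier determination of the low-rate exponent with feedback for $L\ge2$. We show that feedback extends the range of slopes from $L$ to an explicit number $\rho_L\ge k^2-1$, and that the reliability function is linear at lower rates. Our subject is $L\ge2$, although the proofs do not exclude $L=1$.

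The standard tool in these problems is halving. Suppose that message $m$ being the true one would mean that $d_m$ errors have occurred so far, and give it the weight $e^{-\theta d_m}$. If the messages can be divided into two sets of equal weight, one for each input bit, then the total weight is multiplied by $(1+e^{-\theta})/2$ whichever bit is received. Repeating this leads to the Hamming bound. The argument breaks down when a few messages hold most of the weight. The quantity that then matters is the \emph{imbalance} of a probability vector $s$,
\begin{equation}\label{imb}
\Delta(s)=\min_A\Big|\sum_{m\in A}s_m-\sum_{m\notin A}s_m\Big|.
\end{equation}
Under the best division, the $s$-average of the $d_m$ grows by at least $(1-\Delta(s))/2$ per bit. To reach \eqref{r} we therefore seek weights whose imbalance never exceeds $1/k$, which is exponentially small in $L$. Capping all weights at $1/(L+1)$ is far from enough. It allows both $L+1$ and $L+2$ equal weights, and one of these numbers is odd.

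The remedy is a barrier. In the game of \cite{AC}, solved in \cite{AC2}, workload is rejected down to the level at which its marginal cost equals the price of rejection. Above that level the value is linear. Here the workload is a smoothed maximum of the scores of the messages, and the marginal cost of a score is the weight of that message. Since the receiver may keep $L$ messages, we let the encoder lower $L$ scores in its bookkeeping, at the unit prices $1/k,2/k,\ldots,2^{L-1}/k$. The barrier conditions then pin the weights of some messages at $1/k,2/k,4/k,\ldots$, and bound all other weights by the next term of this sequence. Any such vector has imbalance at most $1/k$.

The lower bound on the cost also has a parallel in \cite{AC}. The maximizer uses a fixed rule until a threshold is met, and then switches to another, at a time that depends on the opponent's policy. In our game there are up to $L$ such switches. A change of measure carries this strategy over to the memoryless channel.

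The upper bound comes from a single inequality for the change of the workload in one step, which serves both kinds of noise. As in \cite{AC}, the resulting policy is stationary: once its parameters are fixed, it depends only on the current scores. We invoke no theorem of \cite{AC}. Smoothing a maximum by a concave regularizer and capping weights are familiar in online learning \cite{CL,WK}, and steering by the gradient at an auxiliary point is in the spirit of extremal aiming \cite{KS}. We do not treat larger input alphabets or the computational cost of encoding.

Section \ref{s2} describes the two models and states the results. Section \ref{s3} develops the properties of the game. Section \ref{s4} bounds the performance of an arbitrary encoder, and Section \ref{s5} constructs an encoder that meets these bounds. Two elementary lemmas are placed in the Appendix.

\medskip
Logarithms are natural, $[M]=\{1,\ldots,M\}$ and $y^t=(y_1,\ldots,y_t)$. For $x\in\R^M$, $x_{(1)}\ge\cdots\ge x_{(M)}$ are the ordered coordinates, $\|x\|$ is the Euclidean norm, and $x(A)=\sum_{m\in A}x_m$. The indicator vector of $A$ is $\one_A$, and $\one_m=\one_{\{m\}}$. The set of probability vectors in $\R^M$ is $\mathbb S$. Entropy, relative entropy and binary entropy are denoted by $H$, $D$ and $h$.

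\section{Model and results}\label{s2}

\subsection{Model description}

Fix the list size $L\ge1$, and let $k$ and $r$ be as in \eqref{r}. An \emph{encoder} $f$ of length $n$ for $M$ messages, with output alphabet $\Y$, is a sequence of maps $f_t:[M]\times\Y^{t-1}\to\{0,1\}$, $1\le t\le n$. When the message is $m$, the bit sent at time $t$ is $f_t(m,y^{t-1})$. The case $M\le L$ is trivial, and we assume $M>L$ when constructing encoders.

Under \emph{adversarial noise}, $\Y=\{0,1\}$. Let
\[
d_m(y^t)=\#\{u\le t: f_u(m,y^{u-1})\ne y_u\}.
\]
The encoder \emph{corrects $\nu$ errors} if, for every $y^n$, at most $L$ messages satisfy $d_m(y^n)\le\nu$. Let $\nu_L(n,M)$ be the largest $\nu$ for which such an encoder exists, given $n$ and $M$. Let $M_L(n,\nu)$ be the largest such $M$, given $n$ and $\nu$.

Under \emph{memoryless noise}, an input $x$ produces the output $y$ with probability $W_x(y)$.

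\begin{assumption}\label{ass}
The set $\Y$ is finite, $W_0\ne W_1$, and all $W_x(y)$ are positive. There is an involution $y\mapsto\bar y$ of $\Y$ such that $W_1(y)=W_0(\bar y)$.
\end{assumption}

The basic example is the binary symmetric channel. Put $b=\max_y|\log(W_0(y)/W_1(y))|$. The likelihood of message $m$ is
\[
\pi_m(y^t)=\prod_{u\le t}W_{f_u(m,y^{u-1})}(y_u).
\]
With equally likely messages, the best list consists of $L$ messages of largest likelihood. Its error probability is
\begin{equation}\label{P}
P(f)=\frac1M\sum_{y^n}e^{g(\log\pi(y^n))},\qquad g(\ell)=\log\sum_{j>L}e^{\ell_{(j)}}.
\end{equation}
Up to a constant factor, this is the expected exponential of the terminal cost $g$ of the controlled process $\log\pi$, driven by independent uniform outputs. It is thus a risk-sensitive cost. Its value is $P_L(n,M)=\min_fP(f)$.

\subsection{The game and main results}

The game has state $d\in\R^M$, which starts at zero. In each round the minimizer shows a map $\varphi:[M]\to\{0,1\}$, the maximizer answers with a bit $\sigma$, and $d_m$ increases by one for every $m$ with $\varphi(m)\ne\sigma$. The payoff is $(-d)_{(L+1)}$ at the end of play. A strategy for the minimizer is the same thing as an encoder for adversarial noise.

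The function $p\mapsto p^r(1-p)^{1-r}$ increases on $(0,r)$ from $0$ to $e^{-h(r)}>1/2$. Define $p_L\in(0,r)$ and $\theta_L>0$ by
\begin{equation}\label{pL}
p_L^{\,r}(1-p_L)^{1-r}=\frac12,\qquad \theta_L=\log\frac{1-p_L}{p_L},
\end{equation}
and let
\[
C_L(\tau)=\begin{cases}
\log2-h(\tau),&0<\tau\le p_L,\\
\theta_L(r-\tau),&p_L\le\tau\le r,\\
0,&r\le\tau<1.
\end{cases}
\]
By \eqref{pL}, the first two expressions agree at $p_L$. The middle piece is the tangent from $(r,0)$ to the Hamming bound.

\begin{theorem}\label{main1}
For every fixed $M\ge k$, $\lim_n\nu_L(n,M)/n=r$. Moreover, for every $\tau\in(0,1)$,
\[
\lim_{n\to\infty}\frac1n\log M_L(n,\lfloor\tau n\rfloor)=C_L(\tau).
\]
\end{theorem}

The radii are thus $1/3,\,3/7,\,7/15,\,15/31,\ldots$, and every smaller fraction of errors can be corrected at a positive rate. By Lemma \ref{A2}, $p_L\ge\frac12-\frac1k$. Hence, at $\tau=\frac12-\varepsilon$, a list of size $\lceil\log_2(1/\varepsilon)\rceil$ attains the rate $\log2-h(\tau)$ exactly.

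For memoryless noise let
\[
\mu(a)=\log\sum_yW_0(y)^{1-a}W_1(y)^a,\qquad E_*=-\mu(r),
\]
\[
E_0(\rho)=-\log\sum_y\Big(\tfrac12W_0(y)^{\frac1{1+\rho}}+\tfrac12W_1(y)^{\frac1{1+\rho}}\Big)^{1+\rho}.
\]
The function $\mu$ is convex and symmetric about $1/2$. The function $E_0$ is Gallager's function, and $C=E_0'(0)$ is the capacity. By Lemma \ref{A2}, there is a unique $\rho_L$ with $E_0(\rho_L)=E_*$, and $\rho_L\ge k^2-1$. Set
\begin{equation}\label{EL}
\mathcal E_L(R)=\max_{0\le\rho\le\rho_L}\{E_0(\rho)-\rho R\}.
\end{equation}

\begin{theorem}\label{main2}
Let Assumption \ref{ass} hold. For every fixed $M\ge k$, $\lim_n n^{-1}\log P_L(n,M)=-E_*$. Moreover, for every $R\in(0,C)$,
\[
\lim_{n\to\infty}\frac1n\log P_L(n,\lceil e^{nR}\rceil)=-\mathcal E_L(R).
\]
\end{theorem}

Bounds for finite $n$, valid for an explicit encoder, appear in Theorem \ref{upper}.

\section{Some properties of the game}\label{s3}

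We begin with the maximizer. The following bound is due to Gupta and Zhang \cite{GZ}. We prove it in the form in which it will be used.

\begin{proposition}\label{max}
In the game with $k$ messages and $t$ rounds, the maximizer has a strategy under which, whatever maps are shown, at least $L+1$ messages end with $d_m\le\lceil rt\rceil$.
\end{proposition}

\begin{proof}
Call the integer $\beta_m=\lceil rt\rceil-d_m$ the credit of $m$. It may be negative. Let $k_j=2^{j+1}-1$, so that $k_j=2k_{j-1}+1$. Suppose that $u$ rounds remain, and that $S$ is a set of $k_j$ messages with
\begin{equation}\label{inv}
\max_{m\in S}\beta_m\le u,\qquad \beta(S)\ge\tfrac12(k_j-1)u.
\end{equation}
We claim that the maximizer can leave $j+1$ members of $S$ with nonnegative final credit. Since \eqref{inv} holds at the start with $j=L$ and $u=t$, this will prove the proposition.

If $j=0$, the only member of $S$ has nonnegative credit, and the maximizer always agrees with it. For $j\ge1$ we use induction on $j+u$.

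Suppose first that some $m\in S$ has $\beta_m=u$. Its final credit is then nonnegative however the play continues. The other $2k_{j-1}$ members have total credit at least $(k_{j-1}-1)u$. Those $k_{j-1}$ of them with the largest credits therefore satisfy \eqref{inv} with $j-1$ in place of $j$. By induction they supply $j$ further messages.

Otherwise all credits in $S$ are at most $u-1$. Since $\beta(S)\ge0$, this forces $u\ge1$. The maximizer answers with the bit that $\varphi$ assigns to the majority of $S$. At most $(k_j-1)/2$ members lose a unit of credit, so \eqref{inv} holds with $u-1$ in place of $u$.
\end{proof}

We turn to the minimizer. Fix parameters $N\ge1$ and $K>0$. For $v\in\R^M$ let
\begin{equation}\label{Psi}
\Psi(v)=\max_{s\in\mathbb S}\{s\cdot v+NH(s)-K\|s\|^2\}.
\end{equation}
By Lemma \ref{A1}, the maximum is attained at a unique point $s(v)$, all of whose coordinates are positive, and $\nabla\Psi(v)=s(v)$. Define the prices
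\[
c_i=2^{i-1}/k,\qquad i=1,\ldots,L+1,
\]
and note that they sum to one.

\begin{definition}
The workload of a score vector $\ell\in\R^M$ is
\begin{equation}\label{Phi}
\Phi(\ell)=\min\Big\{\sum_{i=1}^Lc_iz_i+\Psi\Big(\ell-\sum_{i=1}^Lz_i\one_{m_i}\Big):\ m_1,\ldots,m_L\in[M],\ z\in[0,\infty)^L\Big\}.
\end{equation}
The $m_i$ are not required to be distinct. Given a minimizer, we call $v=\ell-\sum_iz_i\one_{m_i}$ the reduced score, and $s(v)$ the barrier weights.
\end{definition}

\begin{proposition}\label{bar}
Let $M>L$.

(i) The minimum in \eqref{Phi} is attained, $\Phi(0)\le N\log M$, and $\Phi(\ell)\ge g(\ell)-K\ge\ell_{(L+1)}-K$.

(ii) The barrier weights $s$ of any minimizer satisfy $\Delta(s)\le1/k$.
\end{proposition}

\begin{proof}
(i) For any choice of the $m_i$ and $z$, the vector $v=\ell-\sum_iz_i\one_{m_i}$ differs from $\ell$ in at most $L$ coordinates. Lemma \ref{A1} thus gives
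\[
\Psi(v)\ge\log\sum_me^{v_m}-K\ge g(\ell)-K.
\]
This proves the lower bound. It also shows that the continuous objective in \eqref{Phi} tends to infinity with $\|z\|$, so the minimum is attained. Taking $z=0$ gives $\Phi(0)\le\Psi(0)\le N\log M$.

(ii) The derivative of the objective in $z_i$ is $c_i-s_{m_i}$. If $z_i>0$, it vanishes. If $z_i=0$, it is nonnegative. In the latter case $m_i$ can be replaced by any message without changing $v$ or the objective. We obtain the barrier conditions
\begin{equation}\label{kkt}
z_i>0\ \Rightarrow\ s_{m_i}=c_i,\qquad\qquad z_i=0\ \Rightarrow\ s_m\le c_i\ \text{ for all } m.
\end{equation}

Let $j\in\{0,\ldots,L\}$ be the largest index such that $z_1,\ldots,z_j$ are all positive. The messages $m_1,\ldots,m_j$ have the weights $c_1,\ldots,c_j$, and so they are distinct. Every other message has weight at most $c_{j+1}$. For $j<L$ this follows from \eqref{kkt}, since $z_{j+1}=0$. For $j=L$ it holds because the other messages have total weight $1-\sum_{i\le L}c_i=c_{L+1}$.

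Now build two sets, adding one message at a time to the set that is currently lighter. Start with the messages other than $m_1,\ldots,m_j$. The absolute difference between the weights of the two sets then never exceeds $c_{j+1}$. Continue with $m_j,m_{j-1},\ldots,m_1$, in this order. If the absolute difference is at most $c_{i+1}=2c_i$ before $m_i$ is added, it is at most $c_i$ afterwards. At the end it is at most $c_1=1/k$.
\end{proof}

\section{Lower bound}\label{s4}

\begin{theorem}\label{lower}
(i) If $M\ge k$ then $\nu_L(n,M)<\lceil rn\rceil$. For $\tau\in(0,1)$,
\[
\limsup_n\frac1n\log M_L(n,\lfloor\tau n\rfloor)\le C_L(\tau).
\]

(ii) Let Assumption \ref{ass} hold. For fixed $M\ge k$ and for $R\in(0,C)$,
\[
\liminf_n\frac1n\log P_L(n,M)\ge-E_*,\qquad \liminf_n\frac1n\log P_L(n,\lceil e^{nR}\rceil)\ge-\mathcal E_L(R).
\]
\end{theorem}

In both parts the noise acts in two phases, as in the tangent and straight-line bounds of \cite{Ber,SGB}. The first phase keeps $k$ messages in contention, and the second applies Proposition \ref{max} to them. Part (ii) rests on two lemmas, stated under Assumption \ref{ass}. One transfers Proposition \ref{max} to the channel. The other is the list form of the sphere-packing bound of \cite{Dob}.

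\begin{lemma}\label{l1}
Every encoder of length $t$ for $k$ messages satisfies
\[
\sum_{y^t}\pi_{(L+1)}(y^t)\ge\exp\{-tE_*-b-b\sqrt{kt}\}.
\]
\end{lemma}

\begin{lemma}\label{l2}
Fix $\rho>0$ and let $I=E_0'(\rho)$. There is a constant $\varsigma\ge0$ such that every encoder of length $t\ge1$ for $M\ge4k\exp\{tI+2\varsigma\sqrt t\}$ messages satisfies
\[
\frac1M\sum_{y^t}\sum_{j\ge k}\pi_{(j)}(y^t)\ge\frac12\exp\{-t(E_0(\rho)-\rho I)-2\rho\varsigma\sqrt t\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{lower}]
(i) The first assertion follows by applying Proposition \ref{max} to any $k$ of the messages. For the second it suffices to consider $\tau<r$, because $M_L(n,\nu)$ is nonincreasing in $\nu$ and $C_L(r-)=0$. Put
\[
p=\min\{\tau,p_L\},\qquad \alpha=\frac{r-\tau}{r-p}\in(0,1].
\]
Then $\alpha p+(1-\alpha)r=\tau$ and $\alpha(\log2-h(p))=C_L(\tau)$. For large $n$ let $n_1=\lceil\alpha n\rceil$ and $\nu_1=\lfloor pn_1\rfloor-2$. Since $p<r$,
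\[
\nu_1+\lceil r(n-n_1)\rceil\le pn_1+r(n-n_1)-1\le\tau n-1\le\lfloor\tau n\rfloor.
\]

Consider an encoder that corrects $\lfloor\tau n\rfloor$ errors. For each $m$, the map from $y^{n_1}$ to its pattern of disagreements with the bits sent for $m$ is a bijection of $\{0,1\}^{n_1}$. Thus $d_m(y^{n_1})=\nu_1$ for exactly $\binom{n_1}{\nu_1}$ sequences. If $M\binom{n_1}{\nu_1}\ge k2^{n_1}$, then for some $y^{n_1}$ this equality holds for at least $k$ messages. Applying Proposition \ref{max} to $k$ of them in the remaining rounds leaves $L+1$ messages with $d_m(y^n)\le\lfloor\tau n\rfloor$, a contradiction. Hence
\[
\log M\le n_1\log2-\log\binom{n_1}{\nu_1}+\log k=nC_L(\tau)+O(\log n).
\]

(ii) For fixed $M$, apply Lemma \ref{l1} to any $k$ of the messages and use \eqref{P}.

Let now $M=\lceil e^{nR}\rceil$. Fix an encoder $f$ and a splitting $n=n_1+n_2$. Given $y^{n_1}$, rank the messages by decreasing likelihood. For $1\le i\le M/k$, let the $i$th group consist of the messages of ranks $(i-1)k+1,\ldots,ik$. Write $\pi_m(y^n)=\pi_m(y^{n_1})\pi'_m$. Then $\pi'$ is the likelihood vector of the encoder of length $n_2$ obtained by fixing $y^{n_1}$.

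Let $\pi'^{\,i}$ be the restriction of $\pi'$ to the $i$th group. A list of size $L$ omits, from each group, one of the $L+1$ members with the largest values of $\pi'_m$. Therefore
\[
\sum_{j>L}\pi_{(j)}(y^n)\ge\sum_i\pi_{(ik)}(y^{n_1})\,\pi'^{\,i}_{(L+1)}.
\]
Sum over the last $n_2$ outputs and apply Lemma \ref{l1} to each group. Since $k\sum_i\pi_{(ik)}\ge\sum_{j\ge k}\pi_{(j)}$, this gives
\begin{equation}\label{split}
P(f)\ge\frac1k\exp\{-n_2E_*-b-b\sqrt{kn_2}\}\ \frac1M\sum_{y^{n_1}}\sum_{j\ge k}\pi_{(j)}(y^{n_1}).
\end{equation}

Let $\rho$ attain the maximum in \eqref{EL}. Since $R<E_0'(0)$, we have $\rho>0$. Hence $I=E_0'(\rho)\ge R$, with equality if $\rho<\rho_L$. Put $\alpha=R/I\in(0,1]$. Either $\alpha=1$ or $E_0(\rho)=E_*$, and in both cases
\[
\mathcal E_L(R)=\alpha(E_0(\rho)-\rho I)+(1-\alpha)E_*.
\]
Fix $\varepsilon\in(0,1)$ and take $n_1=\lfloor(1-\varepsilon)\alpha n\rfloor$. For large $n$, Lemma \ref{l2} applies with $t=n_1$. Insert its bound in \eqref{split}, let $n\to\infty$, and then let $\varepsilon\to0$.
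\end{proof}

\begin{proof}[Proof of Lemma \ref{l1}]
The idea is to let the maximizer choose the direction in which each output is tilted. For $\sigma\in\{0,1\}$ define
\[
Q_\sigma(y)=W_\sigma(y)^{1-r}W_{1-\sigma}(y)^re^{E_*}.
\]
This is a probability distribution, since $\mu(r)=\mu(1-r)$. In round $u$, show the maximizer of Proposition \ref{max} the map $\varphi_u=f_u(\cdot,Y^{u-1})$. Let $\sigma_u$ be the answer, and draw $Y_u$ from $Q_{\sigma_u}$. As $\sigma_u$ is a function of $Y^{u-1}$, the law of $Y^t$ is $Q(y^t)=\prod_uQ_{\sigma_u}(y_u)$.

Let $\lambda_u=\log(W_{\sigma_u}(Y_u)/W_{1-\sigma_u}(Y_u))$, and let $\chi_{m,u}$ be the indicator of $\varphi_u(m)\ne\sigma_u$. The definition of $Q_\sigma$ gives
\[
\log\frac{\pi_m(Y^t)}{Q(Y^t)}=-tE_*+\sum_{u\le t}(r-\chi_{m,u})\lambda_u.
\]
By symmetry, the conditional mean of $\lambda_u$ given $Y^{u-1}$ is the constant $\kappa=-\mu'(r)$. It lies in $[0,b]$, since $r<1/2$ and $|\lambda_u|\le b$. With $d_m=\sum_u\chi_{m,u}$, the last sum equals
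\[
\kappa(rt-d_m)+Z_m,\qquad\text{where } Z_m=\sum_{u\le t}(r-\chi_{m,u})(\lambda_u-\kappa).
\]
The terms of $Z_m$ are martingale differences, so $\E_QZ_m^2\le b^2t$. Hence $\E_Q\max_m|Z_m|\le b\sqrt{kt}$.

On every path, Proposition \ref{max} provides $L+1$ messages with $d_m\le rt+1$. Thus
\[
\log\frac{\pi_{(L+1)}(Y^t)}{Q(Y^t)}\ge-tE_*-b-\max_m|Z_m|.
\]
The sum in the lemma equals $\E_Q[\pi_{(L+1)}/Q]$, and Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
Let $N=1+\rho$ and $\omega=\frac12(W_0^{1/N}+W_1^{1/N})$. Define
\[
q(y)=\omega(y)^Ne^{E_0(\rho)},\qquad \iota_x(y)=\log\frac{W_x(y)^{1/N}}{\omega(y)},\qquad V_x(y)=q(y)e^{\iota_x(y)}.
\]
Then $q$ is a probability distribution, $V_0+V_1=2q$, $V_1(y)=V_0(\bar y)$ and $\iota_1(y)=\iota_0(\bar y)$. It follows that each $V_x$ is a probability distribution, and that the law of $\iota_x$ under $V_x$ does not depend on $x$. Let $\varsigma^2$ be the variance of this law. Its mean is $I$, because
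\[
\frac{d}{dN}\,\omega^N=-\frac{\omega^N}2\sum_x\iota_xe^{\iota_x}.
\]
Note also that $W_x=V_x\exp\{-E_0(\rho)+\rho\iota_x\}$.

Let $\mathbb V_m$ be the law of $y^t$ when message $m$ is sent over the channel $V$. Let $S_m=\sum_{u\le t}\iota_{f_u(m,y^{u-1})}(y_u)$. Then
\[
\mathbb V_m=q^{\otimes t}e^{S_m},\qquad \pi_m=\mathbb V_m\exp\{-tE_0(\rho)+\rho S_m\}.
\]
Under $\mathbb V_m$ the terms of $S_m$ are i.i.d. By Chebyshev's inequality, the set $T_m=\{|S_m-tI|\le2\varsigma\sqrt t\}$ satisfies $\mathbb V_m(T_m)\ge3/4$.

Let $B_m$ be the set of $y^t$ for which $m$ is among the $k-1$ most likely messages, with ties broken by index. Since $\sum_mq^{\otimes t}(B_m)=k-1$,
\[
\frac1M\sum_m\mathbb V_m(T_m\cap B_m)\le\frac kM\,e^{tI+2\varsigma\sqrt t}\le\frac14.
\]
Hence $M^{-1}\sum_m\mathbb V_m(T_m\setminus B_m)\ge1/2$. The left side of the asserted inequality is $M^{-1}\sum_m\sum_{y^t\notin B_m}\pi_m(y^t)$. The result follows on restricting the inner sum to $T_m$, where $S_m\ge tI-2\varsigma\sqrt t$.
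\end{proof}

\section{A nearly optimal encoder}\label{s5}

The encoder halves the barrier weights as well as it can. There are two reasons why this suffices. If the halving is almost exact, the entropy term in \eqref{Psi} makes the workload decrease as in the classical argument. If it is not, the heavier set contains only a few messages. The quadratic term in \eqref{Psi} then keeps their weights almost constant during the step. The workload behaves like a linear function of the scores, and the bound $\Delta\le1/k$ controls its change.

The encoder is specified by $N$, $K$ and a scoring function $w:\{0,1\}\times\Y\to\R$.

\emph{Scores.} Initially $\ell=0$. When $y$ is received, $\ell_m$ increases by $w(x_m,y)$, where $x_m$ is the bit that was assigned to $m$. The scores are thus determined by the past outputs.

\emph{Assignment of bits.} Given $\ell$, select a minimizer in \eqref{Phi}, and let $s$ be its barrier weights. Select a set $A$ that attains the minimum in \eqref{imb} and satisfies $s(A)\ge s(A^c)$. Both selections are made by fixed rules. Assign the bit $0$ to the messages in $A$, and the bit $1$ to the others.

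\begin{theorem}\label{upper}
Let $M>L$, $K>0$ and $n\ge1$.

(i) For adversarial noise, take $N=1$ and $w(x,y)=-\theta1_{\{x\ne y\}}$, where $\theta>0$. Put
\[
\Gamma(\theta)=\min\Big\{r\theta,\ \log\frac2{1+e^{-\theta}}\Big\}.
\]
Then for every $y^n$, all but at most $L$ messages satisfy
\[
d_m(y^n)\ge\frac{n\Gamma(\theta)-\log M-K}{\theta}-\frac n{2\sqrt K}.
\]

(ii) Under Assumption \ref{ass}, take $N=1+\rho$, where $0\le\rho\le\rho_L$, and $w(x,y)=\log W_x(y)$. Then
\[
P(f)\le M^\rho\exp\Big\{-nE_0(\rho)+K+\frac{nb}2\sqrt{\frac NK}\Big\}.
\]
\end{theorem}

Both parts follow from an estimate for a single step, whose proof closes the section.

\begin{lemma}\label{step}
Fix $B>0$ and let $\eta=\frac B2\sqrt{N/K}$. Given $\ell$, let $s$ and $A$ be as above, and let $a=s(A^c)$. Then $a\in[r,\frac12]$. Moreover, one of the following two inequalities holds simultaneously for all $\xi=w_0\one_A+w_1\one_{A^c}$ with $|w_0-w_1|\le B$:
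\begin{align}
\Phi(\ell+\xi)-\Phi(\ell)&\le N\log\big(\tfrac12e^{w_0/N}+\tfrac12e^{w_1/N}\big)+\eta,\label{alt1}\\
\Phi(\ell+\xi)-\Phi(\ell)&\le(1-a)w_0+aw_1+\eta.\label{alt2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{upper}]
(i) Here $\ell=-\theta d$, and $(w_0,w_1)$ is either $(0,-\theta)$ or $(-\theta,0)$. Apply Lemma \ref{step} with $B=\theta$. The right side of \eqref{alt1} is $\log\frac{1+e^{-\theta}}2+\eta$, and that of \eqref{alt2} is at most $-r\theta+\eta$. Each step therefore changes $\Phi$ by at most $-\Gamma(\theta)+\eta$. By Proposition \ref{bar}(i), the final scores satisfy
\[
\ell_{(L+1)}\le\Phi(\ell)+K\le\log M+K-n\Gamma(\theta)+\frac{n\theta}{2\sqrt K}.
\]
This is the assertion.

(ii) Here $\ell=\log\pi$. Apply Lemma \ref{step} with $B=b$, and let $\xi(y)$ be the increment of the scores when $y$ is received. If \eqref{alt1} holds, then
\[
\sum_ye^{\Phi(\ell+\xi(y))}\le e^{\Phi(\ell)-E_0(\rho)+\eta}.
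\]
If \eqref{alt2} holds, the same sum is at most $e^{\Phi(\ell)+\mu(a)+\eta}$. Since $a\in[r,\frac12]$ and $\rho\le\rho_L$, we have $\mu(a)\le\mu(r)=-E_*\le-E_0(\rho)$. The displayed bound thus holds in both cases. Iterating it, and using \eqref{P} and Proposition \ref{bar}(i),
\[
P(f)\le\frac{e^K}M\sum_{y^n}e^{\Phi(\ell(y^n))}\le e^KM^{N-1}e^{-nE_0(\rho)+n\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
In view of Theorem \ref{lower}, only achievability remains. Take $K=n^{2/3}$, so that the terms involving $K$ in Theorem \ref{upper} are $O(n^{2/3})$.

For $0<p\le p_L$ and $\theta=\log((1-p)/p)$,
\[
\log\frac2{1+e^{-\theta}}-r\theta=\log\big(2p^r(1-p)^{1-r}\big)\le0,
\]
with equality at $p=p_L$. Thus $\Gamma(\theta)=\log(2(1-p))$ for these $p$, and $\Gamma(\theta_L)=r\theta_L$. For fixed $M$, Theorem \ref{upper}(i) with $\theta=\theta_L$ gives $\nu_L(n,M)\ge rn-O(n^{2/3})$.

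For $0<\tau<r$, choose $p=\min\{\tau,p_L\}$. Then $\Gamma(\theta)-\theta\tau=C_L(\tau)$. If $0<R<C_L(\tau)$ and $M=\lceil e^{nR}\rceil$, the bound in Theorem \ref{upper}(i) exceeds $\tau n$ for large $n$. The encoder then corrects $\lfloor\tau n\rfloor$ errors. For $\tau\ge r$, the trivial bound $M_L\ge L$ suffices. This proves Theorem \ref{main1}.

Theorem \ref{main2} follows from Theorem \ref{upper}(ii). For fixed $M$ take $\rho=\rho_L$, and for $M=\lceil e^{nR}\rceil$ take a maximizer in \eqref{EL}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Write $\Delta=\Delta(s)$, so that $a=(1-\Delta)/2$. By Proposition \ref{bar}(ii), $a\in[r,\frac12]$. Let $v$ be the reduced score. The selected minimizer for $\ell$ is a feasible choice in \eqref{Phi} for $\ell+\xi$. Hence, by Lemma \ref{A1},
\begin{equation}\label{inc}
\Phi(\ell+\xi)-\Phi(\ell)\le\Psi(v+\xi)-\Psi(v)=\max_{s'\in\mathbb S}\{s'\cdot\xi-ND(s'\|s)-K\|s'-s\|^2\}.
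\end{equation}

\emph{Case 1: $\Delta\le\eta/N$.} Drop the quadratic term in \eqref{inc}. By the Gibbs variational formula, the maximum is then
\[
N\log\sum_ms_me^{\xi_m/N}=N\log\big((1-a)e^{w_0/N}+ae^{w_1/N}\big).
\]
Both $a$ and $1-a$ are at most $(1+\Delta)/2$, and $N\log(1+\Delta)\le\eta$. This gives \eqref{alt1}.

\emph{Case 2: $\Delta>\eta/N$.} Every $m\in A$ has $s_m\ge\Delta$. Indeed, if $0<s_m<\Delta$, moving $m$ to $A^c$ would give the smaller difference $|\Delta-2s_m|$. Consequently $|A|\le1/\Delta$. By the Cauchy--Schwarz inequality, for $s'\in\mathbb S$,
\[
(s'-s)\cdot\xi=(w_0-w_1)\big(s'(A)-s(A)\big)\le B\Delta^{-1/2}\|s'-s\|.
\]
Drop the relative entropy term in \eqref{inc}. The maximum is then at most
\[
s\cdot\xi+\max_{x\ge0}\{B\Delta^{-1/2}x-Kx^2\}=s\cdot\xi+\frac{B^2}{4K\Delta}\le s\cdot\xi+\frac{B^2N}{4K\eta}=s\cdot\xi+\eta.
\]
Since $s\cdot\xi=(1-a)w_0+aw_1$, this gives \eqref{alt2}.
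\end{proof}

\appendix
\section{Appendix}

\subsection{The smoothed maximum}

\begin{lemma}\label{A1}
The maximum in \eqref{Psi} is attained at a unique point $s=s(v)$, and all its coordinates are positive. For every $\xi\in\R^M$,
\[
\Psi(v+\xi)-\Psi(v)=\max_{s'\in\mathbb S}\{s'\cdot\xi-ND(s'\|s)-K\|s'-s\|^2\}.
\]
The function $\Psi$ is differentiable, with $\nabla\Psi(v)=s(v)$. Moreover, $\Psi(v)\ge\log\sum_me^{v_m}-K$ and $\Psi(0)\le N\log M$.
\end{lemma}

\begin{proof}
The objective in \eqref{Psi} is strictly concave, and $-x\log x$ has infinite slope at zero. The maximizer is therefore unique and positive, and $v_m-N\log s_m-2Ks_m$ does not depend on $m$. Substituting for $v_m$ shows that, for all $s'\in\mathbb S$,
\[
s'\cdot v+NH(s')-K\|s'\|^2=\Psi(v)-ND(s'\|s)-K\|s'-s\|^2.
\]
Adding $s'\cdot\xi$ and maximizing proves the identity. It implies
\[
s\cdot\xi\le\Psi(v+\xi)-\Psi(v)\le s\cdot\xi+\|\xi\|^2/(4K),
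\]
and hence differentiability. The last two bounds follow from $N\ge1$, $0\le H\le\log M$, $\|s\|\le1$ and the Gibbs variational formula.
\end{proof}

\subsection{On the constants $p_L$ and $\rho_L$}

\begin{lemma}\label{A2}
One has $p_L\ge\frac12-\frac1k$. Under Assumption \ref{ass}, $E_0$ is strictly increasing, the equation $E_0(\rho_L)=E_*$ has a unique solution, and $\rho_L\ge k^2-1$.
\end{lemma}

\begin{proof}
Let $x=2/k$ and $p=(1-x)/2\in(0,r)$. Then
\[
2\log\big(2p^r(1-p)^{1-r}\big)=\log(1-x^2)+\frac1k\log\frac{1+x}{1-x}=\sum_{j\ge1}\Big(\frac1{2j-1}-\frac1j\Big)x^{2j}\le0,
\]
so $p\le p_L$.

Next, let $\gamma_y=\sqrt{W_0(y)W_1(y)}$, $\zeta_y=\frac12\log(W_0(y)/W_1(y))$ and $N=1+\rho$. Using the symmetry of the channel and $1-2r=1/k$,
\[
e^{-E_0(\rho)}=\sum_y\gamma_y\cosh^N(\zeta_y/N),\qquad e^{-E_*}=\sum_y\gamma_y\cosh(\zeta_y/k).
\]
For $\zeta\ne0$, $\cosh^N(\zeta/N)$ decreases strictly to $1$ as $N\to\infty$. Thus $E_0$ increases strictly and continuously to $-\log\sum_y\gamma_y>E_*$. Finally, the function
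\[
\frac{\log\cosh x}{x^2}=\int_0^1u\,\frac{\tanh(ux)}{ux}\,du
\]
is nonincreasing in $|x|$. Hence $\cosh^{k^2}(\zeta/k^2)\ge\cosh(\zeta/k)$, and so $E_0(k^2-1)\le E_*$. The assertions about $\rho_L$ follow.
\end{proof}

\end{document}
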